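\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}

\begin{document}
\title[Typical non-orientable foliations]{Denjoy's theorem and the smooth classification of typical non-orientable foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Denjoy's theorem holds for almost every measured foliation on a closed orientable surface $M$ of any genus $g\geq2$: a foliation of class $C^{1+BV}$ with the same combinatorics has no wandering intervals. This is false for typical orientable foliations. We then classify the smooth foliations in such a topological class. Those of class $C^{2+\alpha}$ with trivial linear holonomy around the singularities are $C^1$-conjugate to transversely affine foliations. Their $C^1$-conjugacy classes form a vector space of dimension $g$, the quotient of $H^1(M;\R)$ by the stable space of the Kontsevich-Zorich cocycle for quadratic differentials.
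\end{abstract}
\maketitle

The smooth theory of foliations on the torus rests on two theorems. By Denjoy's \cite{Den}, a $C^2$ foliation with irrational rotation number is topologically conjugate to a linear one. By Herman's \cite{Her}, the conjugacy is differentiable for almost every rotation number, given a little more smoothness. In higher genus the first theorem is generally regarded as lost. After the examples of \cite{Lev,CG,BHM}, Marmi, Moussa and Yoccoz \cite{MMY10} showed that almost every interval exchange of genus at least two is a factor of an affine one with a wandering interval. The cause is that the Kontsevich-Zorich cocycle, which is non-uniformly hyperbolic \cite{For}, expands the logarithms of the slopes. When these are not expanded there are no wandering intervals \cite{TU}. It was conjectured in \cite{MMY12} that Herman's theorem survives in the absence of wandering intervals, and Ghazouani and Ulcigrai \cite{GU} proved this in genus two. See \cite{BT,FK,GGY} for further developments.

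These results concern orientable foliations, which form a null set in Thurston's space of measured foliations. A typical measured foliation is non-orientable: it is the horizontal foliation of a quadratic differential with simple zeros. Trevi\~no \cite{Tre} proved that the cocycle on $H^1(M;\R)$ is non-uniformly hyperbolic in this setting as well, and that its $g$ positive exponents govern the growth of the homology classes of leaves. The logarithm of the derivative of the holonomy behaves like a cohomology class. By analogy with the orientable case, one therefore expects $g$ obstructions to Denjoy's theorem.

In this paper we show that there are none. For almost every measured foliation on a surface of genus $g\geq2$, \emph{every} foliation of class $C^{1+BV}$ with the same combinatorics is topologically conjugate to it and is ergodic for the Lebesgue measure (Theorem \ref{thm:denjoy}). The positive exponents appear instead as moduli. A foliation of class $C^{2+\alpha}$ in this topological class, with trivial linear holonomy around its singularities, is $C^1$-conjugate to a transversely affine foliation. Exactly $g$ real invariants decide whether two such foliations are $C^1$-conjugate, and all values of the invariants occur (Theorem \ref{thm:main}). When they are not all zero, the conjugacy to the measured foliation is not even H\"older. Thus a typical topological class is not rigid, but it has a finite-dimensional space of smooth structures, each with an affine model. Smoothness is always meant transversally, and we state the theorems for return maps.

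The proofs use a configuration which cannot occur for orientable foliations: a cylinder which fills the surface and whose core curve is separating. Each time the Teichm\"uller geodesic passes near it, every leaf winds around a null-homologous curve, along which the derivative of the holonomy stays bounded. The use of homologically trivial cylinders to force returns is due to Avila and Hubert \cite{AH}, who applied it to the recurrence of the wind-tree model. Here we need such a return at every point, and we also derive from it a mixing estimate for the Lebesgue measure. This estimate replaces the a priori bounds on which \cite{GU} and \cite{BT} rely. Those bounds fail in our setting, where the slopes of the renormalized maps are in general doubly exponential. The boundary operator and the treatment of the cohomological equation are adapted from \cite{MMY05,MMY12}. The passage through M\"obius maps follows the scheme of \cite{KV,CS,GU}.

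The theorems hold in every component of a stratum which contains such a cylinder. We do not know what happens in the other components, and we do not classify foliations whose holonomies around the singularities have logarithms with non-zero sum.

The paper is organized as follows. Section \ref{sec:involutions} introduces the return maps. In Section \ref{sec:KZ} we construct the recurrent configuration and set up the renormalization. Denjoy's theorem is proved in Section \ref{sec:denjoy} and the classification in Section \ref{sec:smooth}. The appendix determines the strata which contain the configuration.

\section{Quadratic Differentials and Linear Involutions}
\label{sec:involutions}

Let $M$ be a closed oriented surface of genus $g$. Let $q$ be a quadratic differential on $M$, with at most simple poles, which is not the square of an abelian differential. We denote by $\Sigma$ the set of its zeros and poles and put $\tau=|\Sigma|$. On the orienting double cover the horizontal and vertical foliations lift to flows, and the deck involution $\sigma$ reverses both. We denote by $\Q$ a connected component of a stratum of such differentials of area one, and ``almost every'' refers to the Masur-Veech measure. The Teichm\"uller flow $g_t$ is taken to multiply horizontal lengths by $e^{-t}$ and vertical lengths by $e^t$.

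\begin{definition}
The component $\Q$ is \emph{separable} if it contains a differential whose horizontal foliation has a single cylinder, which is dense in $M$ and whose core curve separates $M$.
\end{definition}

The principal stratum $\Q(1^{4g-4})$, which is connected, is separable for every $g\geq2$. Indeed, the dual of a one-vertex triangulation of a closed surface of positive genus is a trivalent ribbon graph with one face. Take two such graphs, of genera $1$ and $g-1$, give them equal perimeters, and glue them to the two ends of a flat cylinder. A property of the horizontal foliation which holds for almost every $q$ in the principal stratum holds for Thurston-almost every measured foliation.

Suppose that $q$ has no horizontal saddle connections. A \emph{transversal} is a vertical segment $I$ which issues from a point of $\Sigma$, contains no other point of $\Sigma$, and ends at the first point where some horizontal separatrix meets it. Draw each horizontal separatrix up to its first intersection with $I$, and the one through the endpoint of $I$ up to its second. Together with $I$, these segments cut $M$ into $d=2g+\tau-1$ rectangles, which we call \emph{bands}; see \cite{BL}. Each horizontal side of a band lies on the separatrices of a single point $p\in\Sigma$, and we say that it \emph{belongs} to $p$.

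Let $X$ be the disjoint union of the two lifts of $I$, oriented by the vertical flow. The involution $\sigma$ exchanges them by a decreasing isometry. The first return map $T_0$ of the horizontal flow to $X$ is a minimal exchange of $2d$ intervals $X_a$, $a\in\A$, one for each band and each direction of crossing. It satisfies $\sigma T_0\sigma=T_0^{-1}$. This is a \emph{linear involution} \cite{DN}, written on the orienting cover. The crossing opposite to $a$ is denoted by $\bar a$, so that $X_{\bar a}=\sigma T_0X_a$.

Closing up the crossing $a$ along $I$ gives a class $[a]=-[\bar a]\in H_1(M\setminus\Sigma;\Z)$, and one class for each band gives a basis. We therefore identify $H^1(M\setminus\Sigma;\R)$ with the space of functions $v$ on $X$ which take a constant value $v_a=-v_{\bar a}$ on each $X_a$.

\begin{definition}
A \emph{generalized linear involution} of class $C^k$ is a map $T$ of $X$, with its own intervals $X_a$, such that:
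\begin{itemize}
\item the intervals $X_a$ and $TX_a$ are arranged in $X$ as they are for $T_0$;
\item $T|_{X_a}$ extends to an increasing $C^k$ diffeomorphism between the closures of $X_a$ and $TX_a$;
\item $\sigma T\sigma=T^{-1}$ and $X_{\bar a}=\sigma TX_a$.
\end{itemize}
It is of class $C^{1+BV}$ if it is $C^1$ and $\log DT$ has bounded variation. It is \emph{affine} if $\log DT$ is constant on each $X_a$, in which case $\log DT\in H^1(M\setminus\Sigma;\R)$. It has the \emph{rotation number} of $T_0$ if the forward and backward orbits of the endpoints of the $X_a$ are ordered in $X$ as they are for $T_0$.
\end{definition}

These are the return maps of the transversely $C^k$, or transversely affine, foliations with the combinatorics of the horizontal foliation of $q$. Conjugacies between them will be increasing, commute with $\sigma$ and respect the labels of the intervals.

Let $T$ have the rotation number of $T_0$. Then the two maps have the same finite itineraries. The increasing bijection between the orbits of their endpoints extends to a continuous non-decreasing surjection $h:X\to X$ with $h\circ T=T_0\circ h$. If $h$ is not injective, then $T$ has wandering intervals.

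A shorter transversal $I'\subset I$ has the endpoints of its lifts on these orbits, so it defines a subset $X'\subset X$ for $T$ as well as for $T_0$. The first return map of $T$ to $X'$ is a generalized linear involution with intervals $X'_a$. The images $T^jX'_a$, for $j$ less than the return time, partition $X$ and are called \emph{floors}. They are in order-preserving bijection with the floors of $T_0$. The \emph{induced function} $\varphi'$ of a function $\varphi$ on $X$ is the sum of $\varphi$ along the orbit of a point of $X'$ up to its first return.

Each of the endpoints $x_a^-<x_a^+$ of $X_a$ corresponds to a horizontal side of a band, and so belongs to a point of $\Sigma$. For $\varphi$ continuous on the closure of each $X_a$, we define as in \cite[\S3.1]{MMY12}
$$\partial_p\varphi=\frac12\sum_{x_a^+\text{ belongs to }p}\varphi(x_a^+)-\frac12\sum_{x_a^-\text{ belongs to }p}\varphi(x_a^-),$$
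the values being limits from inside $X_a$. If $\varphi$ is piecewise $C^1$, then
\begin{equation}
\label{eqn:total}
\sum_{p\in\Sigma}\partial_p\varphi=\frac12\int_XD\varphi.
\end{equation}
We write $\partial_pT=\partial_p\log DT$. This is the logarithm of the linear holonomy of the foliation around $p$. It vanishes when the foliation has a smooth transverse invariant measure near $p$.

\begin{lemma}
\label{lem:boundary}
For every $p\in\Sigma$:
\begin{enumerate}
\item $\partial_p\varphi'=\partial_p\varphi$ for any induced function $\varphi'$;
\item $\partial_p(\psi\circ T-\psi)=0$ if $\psi$ is continuous on $X$;
\item for $v\in H^1(M\setminus\Sigma;\R)$, the number $\partial_pv$ is, up to sign, the value of $v$ on a small loop around $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $\varphi$ by zero outside $X$. Since the floors partition $X$, the number $2\partial_p\varphi'$ is the sum of the jumps $\varphi(z-)-\varphi(z+)$ over the endpoints $z$ of floors which belong to $p$. Only the endpoints of the $X_a$ contribute, which gives (1). In the same way $2\partial_p\psi$ and $2\partial_p(\psi\circ T)$ are sums of jumps of $\psi$, at the endpoints of the $X_a$ and of the $TX_a$ respectively. In both sums only the endpoints of $X$ contribute, which gives (2). Finally, a loop around $p$ runs once along each side which belongs to $p$. Such a side appears in $2\partial_pv$ as $x_a^+$ and as $x_{\bar a}^-$, with total contribution $v_a-v_{\bar a}=2v_a$. This gives (3).
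\end{proof}

In particular the numbers $\partial_pT$ are invariants of $C^1$ conjugacy, and $H^1(M;\R)$ is the common kernel of the $\partial_p$ in $H^1(M\setminus\Sigma;\R)$.

\section{Separating Cylinders and the Kontsevich-Zorich Cocycle}
\label{sec:KZ}

From now on $\Q$ is separable. Let $\Q'$ be a connected component of the finite cover of $\Q$ in which a vertical separatrix is marked. The flow $g_t$ is ergodic on $\Q'$; see \cite{Mas82,Vee}, and \cite{BDG} for these covers.

\subsection{A Recurrent Configuration}

For a sequence $c=(c_i)_{i\in\Z}$ in $\A$ we denote by $\bar c=(\bar c_{-i})_{i\in\Z}$ the reversed sequence.

\begin{proposition}
\label{prop:configuration}
There is a non-empty, relatively compact open set $\U\subset\Q'$ with a transversal $I(q)$ along the marked separatrix, depending continuously on $q\in\U$. Its bands have constant combinatorics and have dimensions bounded above and below. Moreover, there is a sequence $c$ of period $r$ with the following properties.
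\begin{enumerate}
\item[(a)] The class $[c_1]+\dots+[c_r]$ vanishes in $H_1(M;\Z)$, and for every $a\in\A$ at least one of $a$, $\bar a$ occurs in $c$.
\item[(b)] If $(w_k)_{k\in\Z}$ is an itinerary of the linear involution of some $q\in\U$, then at least one of the words $w_0\cdots w_r$ and $w_{-r}\cdots w_0$ occurs in $c$ or in $\bar c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q_0\in\Q'$ consist of one horizontal cylinder with separating core. Let $G$ be the union of its horizontal saddle connections and let $4\ell$ be the length of the shortest one. After a horizontal shear there are no vertical saddle connections, so the marked separatrix is dense. Follow it until it has met every horizontal segment of length $\ell/4$. Then continue until it crosses some horizontal saddle connection nearer to one of its ends than it has done before.

The resulting segment $I$ meets every horizontal separatrix, and its endpoint is the first intersection for exactly one of them. So the decomposition into $d$ bands is defined at $q_0$ and persists under perturbation, with bands of length less than $\ell/3$. Both endpoints of $I$ lie in $G$. Hence all closed leaves of the cylinder have the same itinerary $c$, up to direction. If $r$ is the number of crossings in one turn, then (a) holds.

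Consider on $q_0$ the foliation of small slope $\varepsilon>0$, where $\varepsilon$ is not the slope of a saddle connection. It is the horizontal foliation of a differential $q_*$ close to $q_0$, obtained by a vertical shear. We measure lengths horizontally, and we let $R$ be the circumference of the cylinder plus $2\ell$.

We claim that for small $\varepsilon$, every non-singular segment $S$ of slope $\varepsilon$ and length $\ell$ can be prolonged at one of its ends to a segment of length $R$ which can be translated vertically to the middle of the cylinder without meeting $\Sigma$. A leaf of slope $\varepsilon$ crosses the cylinder monotonically, and its consecutive intersections with $G$ are at a distance of order $1/\varepsilon$. There are two cases.
\begin{itemize}
\item If $S$ misses $G$, prolong it in the direction in which it moves away from the nearer boundary. The prolongation and the translation then take place in the open cylinder.
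\item Otherwise $S$ meets $G$ once, at a point of a saddle connection $e$. One end of $e$ is at distance at least $2\ell$ from this point, and we prolong $S$ in the direction opposite to that end. The part of the segment after the intersection lies in the open cylinder, and we translate towards the middle on that side. The part before the intersection has length at most $\ell$, so it passes through the interior of $e$ during the translation.
\end{itemize}
This proves the claim.

Given a crossing of a band of $q_*$, apply the claim to the segment $S$ of length $\ell$ with the same midpoint. Each side of a band contains a point of $\Sigma$ or ends within $\ell/3$ of one, along the same leaf. So, during the translation, no crossing which stays at distance at least $\ell/3$ from the ends of the segment can meet the side of a band. The sequence of these crossings is therefore unchanged. In the middle of the cylinder, for small $\varepsilon$, it is a word of $c$ or $\bar c$. It contains the given crossing and $r$ further crossings on one side of it. This proves (b) for $q_*$.

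Property (b) depends only on the itineraries of length $2r+1$. As $q_*$ has no horizontal saddle connections, these are the same for all differentials in a small neighborhood $\U$ of $q_*$.
\end{proof}

\subsection{Renormalization}

Fix a large $t_*$ for which $g_{t_*}$ is ergodic. For almost every $q\in\Q'$, let $t_1<t_2<\cdots$ be the positive multiples $t$ of $t_*$ with $g_tq\in\U$. By the ergodic theorem $t_n/n$ has a finite limit, so $t_{n+1}-t_n=o(n)$.

Let $I^{(0)}=I$ be any transversal along the marked separatrix of $q$. For $n\geq1$ let $I^{(n)}=I(g_{t_n}q)$, regarded as a transversal for $q$. Its length is comparable to $e^{-t_n}$, and after discarding finitely many times we have $I^{(1)}\subset I^{(0)}$. We speak of the bands, floors and classes $[a]_n$ \emph{of level $n$}.

If $t_*$ is large enough, then for $n\geq1$ we have $I^{(n+1)}\subset I^{(n)}$, and each band of level $n+1$ makes more than $2r$ crossings of level $n$. The largest number $R_n$ of such crossings satisfies
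\begin{equation}
\label{eqn:Rn}
R_n=O(e^{t_{n+1}-t_n})=e^{o(n)}.
\end{equation}

\subsection{The Cocycle}

For $v\in H^1(M\setminus\Sigma;\R)$ put $\|v\|_n=\max_a|v([a]_n)|$. This is the supremum norm of the function induced by $v$ at level $n$. The matrices which express the basis of level $n+1$ in the basis of level $n$ form a cocycle over the return map of $g_{t_*}$ to $\U$. It is the Kontsevich-Zorich cocycle on $H^1(M\setminus\Sigma;\R)$.

These matrices are unimodular, and by the first bound in (\ref{eqn:Rn}) and Kac's lemma the logarithms of their norms are integrable. So the theorem of Oseledets gives, for almost every $q$, a splitting $H^1(M\setminus\Sigma;\R)=\bigoplus E_j$ and exponents $\chi_j$ such that
\begin{equation}
\label{eqn:oseledets}
\|u\|_n=e^{\chi_jn+o(n)}\|u\|_0\quad\text{uniformly in }u\in E_j.
\end{equation}
Moreover the projections onto the $E_j$ have norm $e^{o(n)}$ with respect to $\|\cdot\|_n$. The \emph{stable space} $E^s$ is the sum of the $E_j$ with $\chi_j<0$.

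\begin{theorem}[Trevi\~no \cite{Tre}]
\label{thm:trevino}
The Lyapunov exponents $\pm\lambda_1^+,\dots,\pm\lambda_g^+$ of the Kontsevich-Zorich cocycle on $H^1(M;\R)$, over any component of a stratum of non-orientable quadratic differentials, are non-zero.
\end{theorem}

On the quotient by $H^1(M;\R)$ the cocycle only permutes the functionals $\partial_p$. Hence $E^s$ is a subspace of $H^1(M;\R)$ of dimension $g$, and $\|u\|_n$ grows exponentially for every $u\in H^1(M;\R)\setminus E^s$.

We will not need the spectrum to be simple. The invariant and anti-invariant spectra $\lambda_i^+$ and $\lambda_i^-$ of the orienting cover are each simple \cite{BDG}, but their joint simplicity, conjectured in \cite{Tre}, can fail. Indeed, by \cite[Theorem 2]{EKZ} we have $\sum\lambda_i^--\sum\lambda_i^+=\frac14\sum1/(n_j+2)$, the last sum being over the odd orders $n_j$ of the singularities. On $\Q(4,-1^4)$ this reads $1+\lambda_2^--\lambda_1^+=1$.

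\section{Denjoy's Theorem for Non-Orientable Foliations}
\label{sec:denjoy}

Fix $q$ as in Section \ref{sec:KZ}, and let $T$ be a generalized linear involution of class $C^{1+BV}$ with the rotation number of $T_0$. Let $F_n$ be its first return map to the set $X^{(n)}$ of level $n$, with intervals $X_a^{(n)}$. Put $f=\log DT$, so that $f_n=\log DF_n$ is the induced function, and let $V$ be the sum of the variations of $f$ on the $X_a$.

The floors over $X_a^{(n)}$ are disjoint. Hence
\begin{equation}
\label{eqn:distortion}
\operatorname{osc}_{X_a^{(n)}}\log DT^j\leq V\quad\text{for all $j$ up to the return time.}
\end{equation}
Define $v_n\in H^1(M\setminus\Sigma;\R)$ by
$$v_n([a]_n)=\log\frac{|F_nX_a^{(n)}|}{|X_a^{(n)}|}.$$
This changes sign when $a$ is replaced by $\bar a$, because $\sigma$ is an isometry. By the mean value theorem it is a value of $f_n$ on $X_a^{(n)}$.

In what follows $n\geq1$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $T$ and $\U$, but not on $n$.

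\begin{lemma}
\label{lem:koksma}
We have $\sum_{i=1}^rv_n([c_i]_n)=O(1)$. Consequently $DF_n^r(x)\asymp1$ whenever the first $r$ letters of the itinerary of $x$ under $F_n$ form a word of $c$ or $\bar c$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:boundary}(1) and (\ref{eqn:distortion}), $|\partial_pv_n-\partial_pT|\leq2dV$ for every $p$. By Proposition \ref{prop:configuration}(a), the class $\sum[c_i]_n$ is an integer combination of small loops around the points of $\Sigma$. The coefficients are bounded, since the combinatorics of the bands does not depend on $n$. The first assertion now follows from Lemma \ref{lem:boundary}(3), and the second from the first and (\ref{eqn:distortion}).
\end{proof}

\begin{lemma}
\label{lem:mesh}
There is $\theta<1$ such that $|Q|\leq\theta|P|$ whenever $Q$ is a floor of level $n+1$ contained in a floor $P$ of level $n$. In particular the floors of level $n$ have length $O(\theta^n)$.
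\end{lemma}
\begin{proof}
It suffices to show that $|P\setminus Q|\gtrsim|Q|$, and by (\ref{eqn:distortion}) we may assume that $P=X_a^{(n)}$. A word of $r+1$ letters in $c$ or $\bar c$ begins and ends with the same letter. So Proposition \ref{prop:configuration}(b) and Lemma \ref{lem:koksma} show that, up to a finite set, $Q=Q^+\cup Q^-$, where $F_n^{\pm r}$ maps $Q^\pm$ into $P$ with derivative $\asymp1$. The images are disjoint from $Q$, because the return times of $F_n$ to $X^{(n+1)}$ exceed $r$. One of the sets $Q^\pm$ has measure at least $|Q|/2$, and the lemma follows.
\end{proof}

The next lemma is the mixing estimate. The lengths of the intervals $X_a^{(n)}$ may differ by doubly exponential factors, so it is stated in terms of proportions. Fix $n$ and write $F=F_n$, $Y=X^{(n)}$ and $Y_a=X_a^{(n)}$. Let $\rho$ be the measure on $Y$ which restricts to the normalized Lebesgue measure on each $Y_a$. The involution $\sigma F$ maps $Y_a$ onto $Y_{\bar a}$, and by (\ref{eqn:distortion}) its Jacobian with respect to $\rho$ is $\asymp1$.

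\begin{lemma}
\label{lem:mixing}
Let $E^\circ\subset E\subset Y$ be measurable sets, both invariant under $\sigma F$, such that $F^jE^\circ\subset E$ for $|j|\leq r$. Then
$$\rho(E^\circ\cap Y_b)\lesssim\rho(E\cap Y_a)\quad\text{for all }a,b\in\A,$$
with a constant which does not depend on the sets.
\end{lemma}
\begin{proof}
Define $m_i$ for $i\in\Z$ by $m_0=1$ and $m_{i+1}=m_i|FY_{c_i}|/|Y_{c_{i+1}}|$. By Lemma \ref{lem:koksma} we have $m_{i+r}\asymp m_i$. Let
$$K_i^\pm=\{x\in Y:F^{\pm j}x\in Y_{c_{i\pm j}}\text{ for }0\leq j\leq r\}.$$
By (\ref{eqn:distortion}), for $0\leq j\leq r$ the Jacobian of $F^{\pm j}$ on $K_i^\pm$ with respect to $\rho$ is $\asymp m_{i\pm j}/m_i$. Put
$$Z=\max_{0\leq i<r,\ \pm}\frac{\rho(E^\circ\cap K_i^\pm)}{m_i},\qquad M_a=\max\{m_i:0\leq i<r,\ c_i\in\{a,\bar a\}\}.$$
The last set is not empty, by Proposition \ref{prop:configuration}(a).

The involution $\sigma F$ reverses itineraries. So by Proposition \ref{prop:configuration}(b), up to a finite set, $Y_b$ is covered by the sets $K_i^\pm$ with $c_i=b$ and the sets $\sigma FK_i^\pm$ with $c_i=\bar b$. Hence
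\begin{equation}
\label{eqn:upper}
\rho(E^\circ\cap Y_b)\lesssim ZM_b.
\end{equation}
Now let $K_i^\pm$ realize $Z$, let $i'$ realize $M_a$, and choose $0\leq j<r$ with $i\pm j\equiv i'\pmod r$. The set $F^{\pm j}(E^\circ\cap K_i^\pm)$ is contained in $E\cap Y_{c_{i'}}$ and has measure $\asymp ZM_a$. Applying $\sigma F$ if $c_{i'}=\bar a$, we get
\begin{equation}
\label{eqn:lower}
\rho(E\cap Y_a)\gtrsim ZM_a.
\end{equation}
For $E^\circ=E=Y$ the left-hand sides of (\ref{eqn:upper}) and (\ref{eqn:lower}) are equal to $1$, so $M_a\asymp M_b$ for all $a$ and $b$. These numbers do not depend on the sets. Thus (\ref{eqn:upper}) and (\ref{eqn:lower}) give the lemma.
\end{proof}

We can now prove our first main result.

\begin{theorem}[Denjoy's theorem for a typical quadratic differential]
\label{thm:denjoy}
Let $\Q$ be separable, for instance the principal stratum in genus $g\geq2$. For almost every $q\in\Q$ and every transversal, the following holds. If $T$ is a generalized linear involution of class $C^{1+BV}$ with the rotation number of $T_0$, then $h$ is a homeomorphism and $h^{-1}$ is H\"older continuous. Moreover, every measurable set invariant under $T$ and $\sigma$ has zero or full Lebesgue measure.
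\end{theorem}

No assumption is made on the holonomy around the singularities. The injectivity of $h$ uses only that the geodesic of $q$ returns to $\U$ infinitely often, so it also holds for a residual set of $q$.

The theorem can be compared with the deviation theorem of \cite{Tre}. According to that result, the homology class of a typical leaf segment of length $L$ reaches size $L^{\lambda_1^++o(1)}$. Proposition \ref{prop:configuration} shows that nevertheless, from every point of every non-singular leaf, the class returns to zero infinitely often in at least one direction.

\begin{proof}[Proof of Theorem \ref{thm:denjoy}]
The floors of level $n$ of $T_0$ have length $\asymp e^{-t_n}$. So an interval of length less than a small multiple of $e^{-t_n}$ meets at most two of them. By Lemma \ref{lem:mesh} its preimage under $h$ has length $O(\theta^n)$. Thus $h$ is injective, and $h^{-1}$ is H\"older because $t_{n+1}=O(n)$.

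Let $E$ be invariant under $T$ and $\sigma$, and suppose that its complement has positive measure. At a density point of the complement, the proportion of $E$ in the floor of level $n$ tends to zero. By (\ref{eqn:distortion}), so does its proportion in the base interval of that floor. By Lemma \ref{lem:mixing}, applied to $E\cap X^{(n)}$ in both roles, so does its proportion in every $X_b^{(n)}$. By (\ref{eqn:distortion}) again, so does its proportion in all floors of level $n$, uniformly. Hence $|E|=0$.
\end{proof}

\section{Smooth Classification}
\label{sec:smooth}

\subsection{Decay of the nonlinearity}

In this subsection $T$ is of class $C^{2+\alpha}$, with $0<\alpha\leq1$, and satisfies $\sum_p\partial_pT=0$. The \emph{nonlinearity} of a diffeomorphism $\Phi$ is $N\Phi=D\log D\Phi$. It obeys the chain rule $N(\Psi\circ\Phi)=(N\Psi\circ\Phi)\,D\Phi+N\Phi$. Put
$$\nu_a^{(n)}=\int_{X_a^{(n)}}NF_n\,dx.$$
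The map $\sigma F_n$ is decreasing and $f_n\circ\sigma F_n=-f_n$, so $\nu_{\bar a}^{(n)}=\nu_a^{(n)}$. By (\ref{eqn:total}) and Lemma \ref{lem:boundary}(1),
\begin{equation}
\label{eqn:zeromean}
\sum_{a\in\A}\nu_a^{(n)}=0.
\end{equation}

\begin{lemma}
\label{lem:moebius}
On each $Y_a=X_a^{(n)}$ there is a function $\psi_a\asymp1$ with $\int\psi_a\,d\rho=1$ such that
$$NF_n\,dx=\big(\nu_a^{(n)}\psi_a+O(\theta^{\alpha n})\big)\,d\rho.$$
\end{lemma}
\begin{proof}
Let $P_k=T^kY_a$ be the floors over $Y_a$ and let $l_k=|P_k|$. Then $\sum l_k\leq|X|$, and Lemma \ref{lem:mesh} gives $\sum l_k^{1+\alpha}\lesssim\theta^{\alpha n}$. Let $\Phi_k$ be the map $T|_{P_k}$, rescaled affinely to a diffeomorphism of $[0,1]$. Its nonlinearity is $O(l_k)$ and has oscillation $O(l_k^{1+\alpha})$.

The M\"obius map $x\mapsto x/(\beta+(1-\beta)x)$ has nonlinearity $2(\beta-1)/(\beta+(1-\beta)x)$, with integral $2\log\beta$. Let $G_k$ be the map of this form with $\int NG_k=\int N\Phi_k$. In the supremum norm,
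$$\|N\Phi_k-NG_k\|\lesssim l_k^{1+\alpha},\qquad\|NG_k\|+\|DNG_k\|\lesssim l_k.$$
The derivatives of $\Phi_k$ and $G_k$ agree somewhere, so also $\|\log D\Phi_k-\log DG_k\|\lesssim l_k^{1+\alpha}$.

Let $\Phi^{(k)}$ and $G^{(k)}$ be the compositions of the first $k$ maps. Their derivatives are $\asymp1$. If $\Delta_k=\|\log D\Phi^{(k)}-\log DG^{(k)}\|$, then $\|\Phi^{(k)}-G^{(k)}\|\lesssim\Delta_k$, and so
$$\Delta_{k+1}\leq(1+O(l_k))\Delta_k+O(l_k^{1+\alpha}).$$
Therefore $\Delta_k\lesssim\theta^{\alpha n}$ for all $k$. By the chain rule, the nonlinearities of the full compositions differ by
$$O\Big(\sum_k\big(l_k^{1+\alpha}+l_k\Delta_k\big)\Big)=O(\theta^{\alpha n}).$$
The full composition of the $\Phi_k$ is the rescaled branch of $F_n$. That of the $G_k$ is a M\"obius map with $\beta\asymp1$, whose nonlinearity is a multiple of a function $\psi_a\asymp1$ of integral one. Integrating, we find that the multiple is $\nu_a^{(n)}+O(\theta^{\alpha n})$.
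\end{proof}

\begin{proposition}
\label{prop:decay}
There is $\delta>0$ such that $f_n$ has oscillation $O(e^{-\delta n})$ on each $X_a^{(n)}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:moebius} it suffices to show that $e_n=\sum_a|\nu_a^{(n)}|$ decays exponentially. Fix $k$ with $4dr\theta^k\leq1/2$. We compare the levels $n$ and $m=n+k$, with the notation of Lemma \ref{lem:mixing} at level $n$.

Let $\gamma=\{b,\bar b\}$ be a band of level $m$, and let $s$ be the return time of $X_b^{(m)}$ under $F$. Put
$$E_\gamma=\bigcup_{0\leq j<s}F^j\big(X_b^{(m)}\cup X_{\bar b}^{(m)}\big),\qquad E_\gamma^\circ=\bigcup_{r\leq j<s-r}F^j\big(X_b^{(m)}\cup X_{\bar b}^{(m)}\big).$$
The involution $\sigma F$ maps $F^jX_b^{(m)}$ to $F^{s-1-j}X_{\bar b}^{(m)}$, so these sets satisfy the hypotheses of Lemma \ref{lem:mixing}. The $E_\gamma$ partition $Y$. The sets $E_\gamma\setminus E_\gamma^\circ$ consist of $4dr$ floors of level $m$ in all, each of $\rho$-measure at most $\theta^k$ by Lemma \ref{lem:mesh}. So if we fix a letter $a_0$ and put $z_\gamma=\rho(E_\gamma^\circ\cap Y_{a_0})$, then $\sum_\gamma z_\gamma\geq1/2$.

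Let $p_{a\gamma}=\int_{E_\gamma\cap Y_a}\psi_a\,d\rho$. Then $\sum_\gamma p_{a\gamma}=1$. By Lemma \ref{lem:mixing} there is $\eta>0$, independent of $n$, such that $p_{a\gamma}\geq\eta z_\gamma$ for all $a$ and $\gamma$. The chain rule, Lemma \ref{lem:moebius} and (\ref{eqn:zeromean}) give
$$\nu_b^{(m)}+\nu_{\bar b}^{(m)}=\int_{E_\gamma}NF\,dx=\sum_a\nu_a^{(n)}(p_{a\gamma}-\eta z_\gamma)+O(\theta^{\alpha n}).$$
The two terms on the left are equal. Taking absolute values and summing over $\gamma$, we obtain
$$e_{n+k}\leq(1-\eta/2)\,e_n+O(\theta^{\alpha n}),$$
which proves the proposition.
\end{proof}

\subsection{Affine models}

Let $T$ be topologically conjugate to $T_0$. Doubling every point in the interior of $X$ which lies on the orbit of an endpoint turns $X$ into a Cantor set $K$. On it $T$ is a minimal homeomorphism, and $\sigma$ is continuous.

\begin{lemma}
\label{lem:coboundary}
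Let $\varphi$ be continuous on the closure of each $X_a$, with $\varphi\circ\sigma T=-\varphi$. Suppose that its induced functions $\varphi_n$ tend to zero exponentially in the supremum norm. Then $\varphi=\psi-\psi\circ T$ for a continuous, $\sigma$-invariant function $\psi$ on $X$.
\end{lemma}
\begin{proof}
Any finite orbit segment can be cut into first return segments of various levels, with at most $2R_n$ segments of level $n$. By (\ref{eqn:Rn}) the Birkhoff sums of $\varphi$ are bounded. The theorem of Gottschalk and Hedlund gives a continuous solution $\psi$ on $K$.

It remains to see that $\psi$ has no jump at a doubled point $z$. Follow the separatrix through $z$ away from its singularity. It never reaches $\Sigma$ or the endpoint of $I$, so along the corresponding half-orbit the map and $\varphi$ are continuous. The jump of $\psi$ is therefore the same at infinitely many doubled points. By uniform continuity it is zero.

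Finally, the symmetry of $\varphi$ shows that $\psi\circ\sigma$ is also a solution, and we replace $\psi$ by $(\psi+\psi\circ\sigma)/2$.
\end{proof}

\begin{proposition}
\label{prop:affine}
For every $v\in H^1(M\setminus\Sigma;\R)$ there is exactly one affine generalized linear involution $T_v$ with the rotation number of $T_0$ and with $\log DT_v=v$.
\end{proposition}
\begin{proof}
Call a measure $\mu$ on the Cantor set $K$ of $T_0$ \emph{conformal} if $\mu(T_0E)=\int_Ee^v\,d\mu$ for every Borel set $E$. We obtain one by Patterson's construction.

The function $v$ has mean zero, since $v\circ\sigma T_0=-v$. The map $T_0$ is uniquely ergodic by Masur's criterion \cite{Mas92}. So the Birkhoff sums $S_jv(x)$ of a typical point are $o(|j|)$ as $j\to\pm\infty$. For $\varepsilon>0$, give the point $T_0^jx$ the weight $\exp(S_jv(x)-\varepsilon|j|)$ and normalize the total mass to $|X|$. The resulting measure is conformal up to a factor $e^{\pm\varepsilon}$, so any weak limit $\mu$ as $\varepsilon\to0$ is conformal. The measure $\sigma_*\mu$ is conformal too, and after averaging we may assume that $\mu$ is $\sigma$-invariant. It has full support by minimality.

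Now give each interval of $K$ bounded by orbits of endpoints a length equal to its $\mu$-measure. Define $T_v$ to be affine of slope $e^{v_a}$ on the interval which corresponds to $X_a$. By conformality it acts on the orbits of the endpoints as $T_0$ does, and these are in the same order. This proves existence.

Suppose that two affine maps have the required properties. By Theorem \ref{thm:denjoy} both are conjugate to $T_0$. The conjugacies carry the Lebesgue measure to $\sigma$-invariant conformal measures $\mu$ and $\mu'$, which determine the maps. The average $\mu''=(\mu+\mu')/2$ defines a third affine map. The density $d\mu/d\mu''$ is invariant under this map and under $\sigma$, so it is constant by the last assertion of Theorem \ref{thm:denjoy}. Hence $\mu=\mu'$.
\end{proof}

For $v=0$ the map $T_v$ is the linear involution $T_0$, so the notation is consistent.

\subsection{The moduli}

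We now come to the classification.

\begin{theorem}[Smooth classification for a typical quadratic differential]
\label{thm:main}
Let $\Q$ be separable, for instance the principal stratum in genus $g\geq2$. For almost every $q\in\Q$ and every transversal, the following hold.
\begin{enumerate}
\item Let $T$ be a generalized linear involution of class $C^{2+\alpha}$, $\alpha>0$, with the rotation number of $T_0$ and with $\sum_p\partial_pT=0$. Then $T$ is $C^1$-conjugate to $T_v$ for some $v\in H^1(M\setminus\Sigma;\R)$.
\item The maps $T_v$ and $T_{v'}$ are $C^1$-conjugate if and only if $v-v'\in E^s$.
\item If in (1) we have $\partial_pT=0$ for all $p$, then $v\in H^1(M;\R)$. In this case the conjugacy $h$ from $T$ to $T_0$ is a $C^1$ diffeomorphism when $v\in E^s$, and is not H\"older continuous otherwise.
\end{enumerate}
\end{theorem}

Thus the $C^1$-conjugacy classes of the maps in (1) are in bijection with the vector space $H^1(M\setminus\Sigma;\R)/E^s$, of dimension $g+\tau-1$. Those with trivial linear holonomy around all the singularities are in bijection with
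$$H^1(M;\R)/E^s\cong\R^g,$$
and the measured foliation is the origin. The hypothesis $\sum_p\partial_pT=0$ cannot be removed from (1). It is invariant under $C^1$ conjugacy, and by (\ref{eqn:total}) it holds for affine maps.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(1) The number $v_{n+1}([a]_{n+1})$ is a value of $f_{n+1}$, hence a sum of at most $R_n$ values of $f_n$. By Proposition \ref{prop:decay}, each of these is within $O(e^{-\delta n})$ of the corresponding value of $v_n$. With (\ref{eqn:Rn}) this gives
$$\|v_{n+1}-v_n\|_{n+1}\leq e^{-\delta n+o(n)}.$$
Let $v_n^j$ be the component of $v_n$ in $E_j$. By (\ref{eqn:oseledets}) and the bound on the projections,
$$\|v_{n+1}^j-v_n^j\|_0\leq e^{-(\delta+\chi_j)n+o(n)}.$$
If $\chi_j\geq0$, then $v_n^j$ converges to some $v^j\in E_j$, and $\|v_n^j-v^j\|_n\leq e^{-\delta n+o(n)}$. If $\chi_j<0$, then summing the same estimate gives $\|v_n^j\|_n\leq e^{-\min(\delta,|\chi_j|)n+o(n)}$. So $v=\sum_{\chi_j\geq0}v^j$ is such that $\|v_n-v\|_n$ decays exponentially.

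By Proposition \ref{prop:decay}, the functions induced by $\varphi=f-v$ then decay exponentially. Theorem \ref{thm:denjoy} allows us to apply Lemma \ref{lem:coboundary}, which gives $f-v=\psi-\psi\circ T$. Let $H$ be the $C^1$ diffeomorphism of $X$ whose derivative is a constant multiple of $e^\psi$. It commutes with $\sigma$, and
$$\log D(HTH^{-1})\circ H=f+\psi\circ T-\psi=v.$$
By Proposition \ref{prop:affine}, $HTH^{-1}=T_v$.

(2) If $v-v'\in E^s$, apply Lemma \ref{lem:coboundary} to $T_v$ and $\varphi=v-v'$. As above, this conjugates $T_v$ to $T_{v'}$ by a $C^1$ diffeomorphism.

Conversely, if there is a $C^1$ conjugacy, then $v-v'$ is the coboundary of a continuous function. By Lemma \ref{lem:boundary} it lies in $H^1(M;\R)$. Its Birkhoff sums are bounded, so $\|v-v'\|_n$ is bounded. By Theorem \ref{thm:trevino} it lies in $E^s$.

(3) We have $\partial_pv=\partial_pT=0$ for all $p$, so $v\in H^1(M;\R)$. If $v\in E^s$, then $h$ is a $C^1$ diffeomorphism by (1) and (2). Otherwise, by Theorem \ref{thm:trevino}, there is $\chi>0$ with $\|v\|_n\geq e^{\chi n}$ for large $n$. Some interval $X_a^{(n)}$ of $T_v$, and hence of $T$, then has length $O(\exp(-e^{\chi n}))$. Its image under $h$ has length $\asymp e^{-t_n}$, where $t_n=O(n)$. So $h$ is not H\"older continuous.
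\end{proof}

\appendix
\section{Strata with a separable component}

Let $\kappa$ be the list of the orders of the singularities. \emph{The stratum $\Q(\kappa)$ has a separable component if and only if $\kappa$ splits into two lists whose sums are $4g_1-2$ and $4g_2-2$, for some integers $g_1,g_2\geq0$.}

The condition is necessary by the Gauss-Bonnet formula, applied to the two sides of a separating closed leaf. Conversely, suppose that such a splitting is given. As in Section \ref{sec:involutions}, it suffices to find, for each of the two lists $(n_1,\dots,n_k)$, a ribbon graph of genus $g_i$ with one face and with valences $n_1+2,\dots,n_k+2$. Such a graph has $e=2g_i-1+k$ edges. It is the same thing as a connected cover of the sphere of degree $2e$, branched over three points with partitions $(2,\dots,2)$, $(n_1+2,\dots,n_k+2)$ and $(2e)$. Branch data over the sphere which satisfy the Riemann-Hurwitz condition and include a totally ramified point are always realizable \cite{EKS}, so the graph exists.

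For holomorphic differentials the condition asks that some of the orders have a sum congruent to $2$ modulo $4$. It fails only when all the orders are divisible by $4$, or when all but two are and those two are congruent to $1$ and $3$. In every other case, Theorems \ref{thm:denjoy} and \ref{thm:main} hold on at least one component, and on the whole stratum when it is connected. The disconnected strata are listed in \cite{Lan}.

\end{document}
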